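\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1}\hspace{0.5cm}\emph{#2}\par\smallskip\noindent\ignorespaces}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp rates in the inviscid limit]{Sharp rates in the inviscid limit for the 2D Euler equations with bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

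\begin{abstract}
We determine the form of the optimal rate in the inviscid limit of the 2D Navier-Stokes equations with bounded initial vorticity. The velocity converges at the rate $\sqrt{\nu t}$ on a time interval independent of the viscosity, and on every bounded interval if the initial vorticity is continuous. We give corresponding $L^p$ rates for the vorticity. We also construct one bounded initial vorticity, with fractional Sobolev regularity, such that for every large $T$ the error on $[0,T]$ is at least $\nu^{e^{-cT}}$ along a sequence of viscosities. Hence the exponential decay of the exponent in Chemin's estimate, and in the known rates for the vorticity, cannot be avoided. The same holds for Yudovich's stability estimate. No external force is used.
\end{abstract}

\maketitle

\section{Introduction}
On the torus $\T=\R^2/\Z^2$ we compare the solution of the Euler equations
\begin{equation}\label{eq:E}
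\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,
\end{equation}
with the solution of the Navier-Stokes equations
\begin{equation}\label{eq:NS}
\partial_t\omega^\nu+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu,\qquad u^\nu=\nabla^\perp(-\Delta)^{-1}\omega^\nu,
\end{equation}
starting from the same mean-zero datum $\omega_0\in L^\infty(\T)$. The solution of \eqref{eq:E} is unique by the theorem of Yudovich \cite{Y}. Our aim is to find how fast $(u^\nu,\omega^\nu)$ converges to $(u,\omega)$ as $\nu\to0$.

For smooth vortex patches the velocity converges in $L^2$ at the rate $\nu^{3/4}$, see \cite{CW,AD}. For general bounded vorticity, with $M=\|\omega_0\|_{L^\infty}$, Chemin \cite{Ch} proved that
\begin{equation}\label{eq:chemin}
\sup_{t\le T}\|u^\nu(t)-u(t)\|_{L^2}\le C(M,T)\,\nu^{\frac12e^{-CMT}};
\end{equation}
see \cite{CDE} for the torus. Seis \cite{Se} improved \eqref{eq:chemin} by a logarithm. He also obtained the bound $\sqrt{\nu t}$ for $t\ll1/|\log\nu|$, and suggested that it gives the correct order for all times. Exponents close to $1/2$ are known under conditions on the mean oscillation of $\omega_0$, see \cite{BEK}.

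Strong convergence of the vorticity was proved by Constantin, Drivas and Elgindi \cite{CDE}, with an algebraic rate for data in Besov spaces. It was extended to unbounded data by Ciampa, Crippa and Spirito \cite{CCS} and by Nussenzveig Lopes, Seis and Wiedemann \cite{NSW}. For bounded data, \cite[Theorem 2.8]{CCS} gives a rate in terms of the modulus of continuity of the translations of $\omega_0$, and \cite{CCS2} gives logarithmic rates. The rates for bounded data rest on \eqref{eq:chemin}, and the algebraic ones inherit its decaying exponent. To our knowledge, it was not known whether this decay really occurs.

We show that it is absent for short times and present for long times. Let $\phi_p(h)=\sup_{|y|\le h}\|\omega_0(\cdot+y)-\omega_0\|_{L^p}$. If $1\le p<q<\infty$ and $q\ge2$, then
\begin{equation}\label{eq:intro1}
\|u^\nu(t)-u(t)\|_{L^q}\le C\sqrt{\nu t},\qquad
\|\omega^\nu(t)-\omega(t)\|_{L^p}\le C\phi_p(\sqrt{\nu t})^{1-p/q}
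\end{equation}
for $t\le c/(qM)$. If $\omega_0$ is continuous, \eqref{eq:intro1} holds on every bounded time interval. The precise statement is Theorem \ref{teo:upper}.

Our main result, Theorem \ref{teo:lower}, goes in the opposite direction. For each $s<1$ there is a datum $\omega_0\in L^\infty\cap W^{s,1}$ such that, for every large $T$,
\begin{equation}\label{eq:intro2}
\sup_{t\le T}\|u^\nu(t)-u(t)\|_{L^1}\ge\nu^{e^{-cT}}\qquad\text{along a sequence }\nu\to0.
\end{equation}
Let $\gamma(T)$ be the supremum of the exponents $\gamma$ such that the left-hand side of \eqref{eq:chemin} is $O(\nu^\gamma)$ uniformly for $M\le1$. Combining the two results with \eqref{eq:chemin} gives
\[
\gamma(T)=\tfrac12\quad\text{for }T\le c,\qquad\qquad e^{-CT}\le\gamma(T)\le e^{-cT}\quad\text{for }T\ge T_0 .
\]
We do not determine the best constants, nor the first time at which $\gamma$ drops below $1/2$.

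The bound \eqref{eq:intro2} passes to every $L^p$ norm of $\omega^\nu-\omega$, and the datum lies in $B^{s/p}_{p,\infty}$. So the exponential decay cannot be removed from the rates of \cite{CDE,CCS} either. In particular, although the Sobolev index of $\omega(t)$ decays only polynomially \cite{BN}, the exponent in the inviscid limit does not, contrary to what is suggested in the introduction of \cite{CCS2}. Behind \eqref{eq:intro2} is an inviscid result, Theorem \ref{teo:holder}: the H\"older exponent of the solution map of \eqref{eq:E} decays exponentially in time.

The proof of \eqref{eq:intro1} uses the stochastic flows of \cite{CI,CCS} and the maximal function estimates of \cite{CDL}. It also uses the exponential integrability of $\nabla u$, which was exploited in \cite{CDE,BN} to propagate regularity. We let the integrability exponent of the error decrease in time, instead of its order in $\nu$.

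For \eqref{eq:intro2} we perturb the steady state of Bahouri and Chemin \cite{BC}, whose strain at distance $r$ from the origin has size $\log(1/r)$. We use the expansion of Kiselev and \v Sver\'ak \cite{KS} and, in the spirit of \cite{EJ}, a model in logarithmic variables. A large smooth perturbation makes the strain change sign at prescribed times and scales. In this flow we place wave packets of the classical Kelvin-Orr type. When a packet is unmixed by the strain it acquires a quadrupole moment, whose field prevents the next, larger packet from doing the same. Removing the smallest packet therefore reverses the behaviour of all the others. Each step takes a fixed time and multiplies the logarithm of the scale by a fixed $\theta<1$.

Cascades from small to large scales have recently given nonuniqueness for \eqref{eq:E} with unbounded vorticity \cite{Choi,HQSZ,Co}. In \cite{Choi} the information is also carried by quadrupole moments, but it is amplified by concentrated vortices of growing amplitude, which are not available here. Separation of \eqref{eq:E} and \eqref{eq:NS} at times of order $\log(1/\nu)$ was obtained in \cite{HHY}.

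\section{The square-root rate}
We first recall the tools we need, and then state and prove \eqref{eq:intro1}.

\subsection{Notation and preliminaries}
We write $\nabla^\perp=(\partial_2,-\partial_1)$ and $u[f]=\nabla^\perp(-\Delta)^{-1}f$. The maximal operator $\mathcal M$ is bounded on $L^r$ for $r>1$, uniformly for $r\ge2$, and
\begin{equation}\label{eq:max}
|f(x)-f(y)|\le C|x-y|\big(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(y)\big).
\end{equation}
By the Calder\'on-Zygmund theorem, $\|\nabla u[f]\|_{L^r}\le Cr\|f\|_{L^\infty}$ for $r\ge2$. The next lemma is a form of Loeper's inequality \cite{Lo}.

\begin{lem}\label{lem:loeper}
Let $f$ be bounded and supported in $E$, and let $X,X':E\to\T$ be injective and measure-preserving. For $1<r<\infty$, with $C_r$ locally bounded in $r$,
\[
\|u[f\circ X^{-1}-f\circ X'^{-1}]\|_{L^r}\le C_r\|f\|_{L^\infty}\|X-X'\|_{L^r(E)}.
\]
\end{lem}
\begin{proof}
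By duality it suffices to bound $\int_Ef\,(\varphi(X)-\varphi(X'))$ when $\|\nabla\varphi\|_{L^{r'}}\le1$. This follows from \eqref{eq:max} and H\"older's inequality.
\end{proof}

Let $X_t$ be the flow of $u$, and let $X^\nu_t(x)=x+\int_0^tu^\nu(\tau,X^\nu_\tau(x))\de\tau+\sqrt{2\nu}\,W_t$, where $W$ is a Brownian motion. Both flows preserve the measure, and (see \cite{CI,CCS})
\begin{equation}\label{eq:rep}
\omega(t)=\omega_0\circ X_t^{-1},\qquad\omega^\nu(t)=\E\big[\omega_0\circ(X^\nu_t)^{-1}\big].
\end{equation}

\subsection{Rates for the velocity and the vorticity}
\begin{thm}\label{teo:upper}
There is an absolute constant $c>0$ with the following property. Let $\omega_0\in L^\infty(\T)$ have zero mean, and let $\kappa$ be its distance in $L^\infty$ from $C(\T)$. Let $1\le p<q<\infty$, $q\ge2$ and $q\kappa T\le c$. Then \eqref{eq:intro1} holds for all $\nu>0$ and $t\le T$, with $C=C(p,q,T,\omega_0)$. If $qMT\le c$, one can take $C=C(p,q,M)$.
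\end{thm}

\begin{rem}
The shear flow $\omega_0=\sin(2\pi nx_1)$ with $n\approx(\nu t)^{-1/2}$ has velocity error comparable to $\sqrt{\nu t}$, so the first bound is optimal. The datum $n^{-s}\omega_0$ shows that the exponent $1-p/q$ in the second bound cannot be replaced by a number larger than $1$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{teo:upper}]
The proof has three steps.

\step{1}{Integrability of the stretching factor.}
Choose a smooth $\omega_0'$ with $\|\omega_0-\omega_0'\|_{L^\infty}\le2c/(qT)$, taking $\omega_0'=0$ if $qMT\le c$. The flow is H\"older continuous, hence so is $\omega_0'\circ X_t^{-1}$, and its velocity is Lipschitz uniformly on $[0,T]$. To the rest of $\omega$ we apply the Calder\'on-Zygmund bound and sum the exponential series. If $c$ is small, we get $|u(t,x)-u(t,y)|\le|x-y|(G(t,x)+G(t,y))$, where $G=G_0+G_1$, $G_0$ is a constant, and
\[
\int_{\T}e^{G_1(t,x)/\beta}\de x\le2,\qquad\beta=\frac1{8qT}.
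\]
Moreover $G_0=0$ when $\omega_0'=0$. Put $\Gamma_{\tau,t}=\exp\int_\tau^t\big(G(\tau',X_{\tau'})+G(\tau',X^\nu_{\tau'})\big)\de\tau'$. Since the flows preserve the measure, Jensen's inequality gives
\begin{equation}\label{eq:Gamma}
\|\Gamma_{\tau,t}\|_{L^r}\le2e^{2G_0T}\qquad\text{for }1/r=2\beta(t-\tau).
\end{equation}
Norms of random functions are taken with respect to $\de x\otimes\de\mathbb P$.

\step{2}{The velocity.}
Let $U=u^\nu-u$ and $d_t=|X_t^\nu-X_t|$. By Gr\"onwall's lemma,
\[
d_t\le\Gamma_{0,t}\sqrt{2\nu}\sup_{\tau\le t}|W_\tau|+\int_0^t\Gamma_{\tau,t}\,|U(\tau,X_\tau^\nu)|\de\tau .
\]
Define $q(t)\in[2q,4q]$ by $1/q(t)=1/(4q)+2\beta t$. H\"older's inequality and \eqref{eq:Gamma} give
\[
\|d_t\|_{L^{q(t)}}\le C\sqrt{\nu t}+C\int_0^t\|U(\tau)\|_{L^{q(\tau)}}\de\tau .
\]
By \eqref{eq:rep} and Lemma \ref{lem:loeper}, $\|U(\tau)\|_{L^{q(\tau)}}\le C_qM\|d_\tau\|_{L^{q(\tau)}}$. A second use of Gr\"onwall's lemma yields $\|U(t)\|_{L^{2q}}\le C\sqrt{\nu t}$.

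\step{3}{The vorticity.}
We repeat the pointwise estimate of Step 2 backward from time $t$. Using \eqref{eq:Gamma} and the bound on $U$, we get $\|(X_t^\nu)^{-1}-X_t^{-1}\|_{L^q}\le Ch$, where $h=\sqrt{\nu t}$. Let $\omega_0^h$ be a mollification of $\omega_0$ at scale $h$, and let $1/r=1/p-1/q$. Then $\|\omega_0-\omega_0^h\|_{L^p}\le\phi_p(h)$. Interpolation between $L^p$ and $L^\infty$ gives $\|\nabla\omega_0^h\|_{L^r}\le Ch^{-1}\phi_p(h)^{1-p/q}M^{p/q}$. By \eqref{eq:rep} and \eqref{eq:max},
\[
\|\omega^\nu(t)-\omega(t)\|_{L^p}\le2\phi_p(h)+Ch\|\nabla\omega_0^h\|_{L^r}.
\]
Since $\phi_p\le2M$, the proof is complete.
\end{proof}

\section{Loss of the rate for large times}
In this section we state the lower bounds and collect estimates for the Biot-Savart law near a corner. The construction occupies Sections \ref{sec:back} and \ref{sec:switch}, and the theorems are proved in Section \ref{sec:end}.

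\subsection{Main results}
\begin{thm}\label{teo:lower}
For every $s\in(0,1)$ there are $c,T_0>0$ and a mean-zero $\omega_0\in W^{s,1}(\T)$ with $\|\omega_0\|_{L^\infty}\le1$ such that the following holds. For every $T\ge T_0$ there is a sequence $\nu_n\to0$ with
\[
\sup_{t\le T}\|u^{\nu_n}(t)-u(t)\|_{L^1}\ge\nu_n^{\,e^{-cT}}.
\]
\end{thm}

\begin{thm}\label{teo:holder}
There are $c,T_0>0$ such that, for every $T\ge T_0$ and every sufficiently small $\eta>0$, there are two solutions of \eqref{eq:E} with vorticity bounded by $1$ and
\[
\|u(0)-u'(0)\|_{L^2}\le\eta,\qquad\sup_{t\le T}\|u(t)-u'(t)\|_{L^1}\ge\eta^{\,e^{-cT}}.
\]
\end{thm}

From now on all vorticities are odd in $x_1$ and in $x_2$. The flow then preserves the cell $\cC=(0,1/2)^2$, and we describe functions by their restriction to $\cC$. We use the coordinates $z=(\log x_1,\log x_2)$ and the derivatives $D_i=x_i\partial_i$. \emph{All $C^n$ norms are taken in the variable $z$}, while $\nabla$ and the $L^r$ norms refer to $x$. Let $\psi[f]=(-\Delta)^{-1}f$ and $\chi[f]=\psi[f]/(x_1x_2)$. The velocity in the coordinates $z$ is
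\begin{equation}\label{eq:v}
v[f]=(u_1/x_1,\,u_2/x_2)=(\chi+D_2\chi,\,-\chi-D_1\chi).
\end{equation}

The construction depends on an integer $N$, a function $g_0\in C_c^\infty(\cC)$ and a large parameter $S$. The symbols $\lesssim$, $\asymp$, $O$, $o$ refer to the limit $S\to\infty$, with everything else fixed.

\subsection{The Biot-Savart law near the origin}
Let $H(x,y)$ be the Dirichlet Green function of $\cC$ divided by $x_1x_2y_1y_2$. It is symmetric, and $\chi[f](x)=\int_\cC y_1y_2H(x,y)f(y)\de y$.

\begin{lem}\label{lem:H}
If $\min\{|x|,|y|\}\le1/4$, then $|\nabla^n_{x,y}H|\le C_n|x-y|^{-4-n}$. If $2|y|\le|x|\le1/4$, then $H=\frac4\pi|x|^{-4}+O(1+|y|^2|x|^{-6})$, and this expansion can be differentiated with $D_x$.
\end{lem}
\begin{proof}
Up to a smooth function, $H$ equals the corresponding kernel of the quadrant. In complex notation this is
\[
H_0=\frac1{4\pi x_1x_2y_1y_2}\log\frac{|x^2-\bar y^2|^2}{|x^2-y^2|^2}=\frac4\pi\int_0^1\frac{\de\tau}{P_\tau},\qquad P_\tau=(1-\tau)|x^2-y^2|^2+\tau|x^2-\bar y^2|^2 .
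\]
The polynomial $P_\tau$ is a sum of squares of quadratic forms, and $P_\tau\ge|x-y|^2|x+y|^2$. Hence $|\nabla^nP_\tau|\le CP_\tau|x-y|^{-n}$, which gives the first claim. The second follows from $P_\tau=|x|^4+O(|x|^2|y|^2)$.
\end{proof}

The first estimate in the next lemma is a version of the key lemma of \cite{KS}.

\begin{lem}\label{lem:KS}
Fix $L$, let $x\in[e^{-LS},1/8]^2$, and let $f$ have compact support in $\cC$. Then
\begin{equation}\label{eq:KS}
\chi[f](x)=\frac4\pi\int_{|y|>|x|}\frac{y_1y_2}{|y|^4}f\de y+O(\|f\|_{L^\infty}),\qquad|v[f](x)|\lesssim S\|f\|_{L^\infty},
\end{equation}
and for every $n\ge0$
\begin{equation}\label{eq:KS2}
|D^{n+1}\chi[f](x)|\lesssim\min\big\{\|f\|_{C^{n+1}},\ \|f\|_{C^n}+S\|D^nf\|_{L^\infty}\big\}.
\end{equation}
\end{lem}
\begin{proof}
We may replace $H$ by $H_0$. Then $f\mapsto\chi[f]$ commutes with $\mathcal E=D_1+D_2$, by scaling. Assume by symmetry that $\tau=x_2/x_1\le1$. With a smooth radial cutoff, write $f=f_1+f_2$, where $f_1$ is supported in $|y|\le4|x|$ and $f_2$ in $|y|\ge2|x|$. By Lemma \ref{lem:H}, $f_2$ satisfies the expansion in \eqref{eq:KS}, and $D\chi[f_2](x)=O(\|f\|_{L^\infty})$.

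For $f_1$, rescale so that $|x|=1$. Then $u[f_1]$ is bounded and log-Lipschitz, while $\psi[f_1]$ and $u_2[f_1]$ vanish on $\{x_2=0\}$. By \eqref{eq:v},
\[
|\chi[f_1]|+|D_2\chi[f_1]|\lesssim\|f\|_{L^\infty},\qquad|D_1\chi[f_1]|\lesssim(1+|\log\tau|)\|f\|_{L^\infty}.
\]
Also $D_1\chi[f_1]=\chi[\mathcal Ef_1]-D_2\chi[f_1]=O(\|f\|_{C^1})$. This proves \eqref{eq:KS}, and \eqref{eq:KS2} for $n=0$.

The equation $-\Delta\psi=f$ reads $(D_2^2+D_2)\chi+\tau^2(D_1^2+D_1)\chi=-\tau f$. Substituting $D_1=\mathcal E-D_2$ expresses $D_2^2\chi$ in terms of $f$, $D\chi$ and $D\mathcal E\chi$. By induction, $D^{n+1}\chi$ is a combination with bounded coefficients of $D\chi[\mathcal E^jf]$, $j\le n$, and of derivatives of $f$ of order less than $n$. The case $n=0$ now gives \eqref{eq:KS2}.
\end{proof}

Our base state is the vorticity equal to $\pi/2$ in $\cC$. Put $\zeta=x_1/x_2$ and
\[
\chi_0=-\log|x|-\tfrac\pi4\zeta+\tfrac12(\zeta-\zeta^{-1})\arctan\zeta .
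\]
The function $x_1x_2\chi_0$ vanishes on the axes and has Laplacian $-\pi/2$. So $\chi[\pi/2]-\chi_0$ is a smooth function of $x$ near the origin. The function $\chi_0+\log|x|$ is bounded in every $C^n$. For $\zeta\le1$, the field \eqref{eq:v} associated with $\chi_0$ is
\begin{equation}\label{eq:v0}
v_0=\big(-z_2-\tfrac32,\ z_2+\tfrac12+\tfrac\pi2\zeta\big)+O(\zeta^2)\qquad\text{in every }C^n.
\end{equation}

\begin{lem}\label{lem:osc}
Let $f$ be supported in a rectangle where $x_1\asymp\bar x_1$ and $x_2\asymp\bar x_2$, and let $m=\bar x_1\bar x_2$. Then $\|u[f]\|_{L^2}\lesssim m^{1/2}\min\{\bar x_1,\bar x_2\}\|f\|_{L^\infty}$. If $|D_j\Theta|\gtrsim\kappa$ and $|D_j^2\Theta|\lesssim\kappa$ on $\supp f$ for some $j$, then
\[
\|u[fe^{\mathrm i\lambda\Theta}]\|_{L^2}\lesssim m^{1/2}\,\frac{\bar x_j}{\lambda\kappa}\,\|f\|_{C^1}.
\]
\end{lem}
\begin{proof}
The first bound follows by duality from Hardy's inequality $\|\varphi/x_j\|_{L^2}\le2\|\partial_j\varphi\|_{L^2}$ in $H^1_0(\cC)$. For the second, put $f_1=x_jf/(\mathrm i\lambda D_j\Theta)$ and write $fe^{\mathrm i\lambda\Theta}=\partial_j(f_1e^{\mathrm i\lambda\Theta})-(\partial_jf_1)e^{\mathrm i\lambda\Theta}$. Apply the first bound to the last term.
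\end{proof}

\section{The background flow}\label{sec:back}
We first design a model flow. We then show that the Euler flow follows it, and finally we estimate the response of the large scales to the small ones.

\subsection{The model}
Put $Z=-z/S$. We call $\rho=\min\{Z_1,Z_2\}$ the \emph{depth} and $\sigma=(Z_1+Z_2)/2$ the \emph{level} of a point. The two \emph{sides} are $\mathsf H=\{Z_1\le Z_2\}$ and $\mathsf V=\{Z_1\ge Z_2\}$. The model flow is
\begin{equation}\label{eq:model}
\dot Z=\Lambda(t,\rho)\,(1,-1),
\end{equation}
with $\Lambda$ defined below. It preserves levels. The depth solves $\dot\rho=\Lambda$ in $\mathsf H$ and $\dot\rho=-\Lambda$ in $\mathsf V$.

Let $a=0.02$ and $K=1000$. Let $P$ be a large absolute constant, and let $\e>0$ be small in terms of $P$ and $s$. Neither depends on $N$ or $g_0$. Set
\[
\theta=1-\e,\qquad\sigma_k=\theta^k,\qquad t_k=kP,\qquad T=t_{N+1}+1 .
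\]
Choose a smooth $Y:[0,\infty)\to[0,3]$, with two derivatives bounded by an absolute constant, such that $\dot Y>0$ on $[0,2)$, $\dot Y<0$ on $(3,4)$, and
\[
Y(t)=\tfrac{1-a}\theta(e^t-1)\ \text{ on }[0,1],\qquad Y=3\ \text{ on }[2,3],\qquad Y=a\ \text{ on }[4,\infty).
\]
Define $\ell(t_k+t)=\sigma_k\big(1-\e Y(t)+\e\dot Y(t)\big)$ for $0\le t\le P$. Then $\ell=\sigma_k(1-\e a)$ on $[t_k+4,t_{k+1}+1]$, so $\ell$ is smooth. Moreover $|\dot\ell|\le C_1\e\ell$ with $C_1$ absolute, and $\ell(t)\le1.1\,\ell(t')$ for $t'\le t$. We fix $P$ so that $e^{P-4}\ge20+3C_1$.

Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. With $\sigma_*=10^{-5}\sigma_N$, put
\begin{gather*}
F(t)=\sigma_*+\frac{\ell(t)}{K\int_0^\infty\varphi},\qquad h(t,\sigma)=\varphi\Big(\frac\sigma{F(t)}\Big)-\varphi\Big(\frac\sigma{\sigma_*}\Big),\\
\Lambda(t,\rho)=-\rho+K\int_0^\rho h(t,\sigma)\de\sigma .
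\end{gather*}
On $[0,T]$ we have $\ell/1000\le F\le\ell/400$, $|\partial_\rho\Lambda|\le K$, and
\begin{equation}\label{eq:Lambda}
\Lambda=\ell-\rho\quad\text{for }\rho\ge F,\qquad\Lambda\ge\rho\quad\text{for }2\sigma_*\le\rho\le\ell/2 .
\end{equation}
Both $h$ and $\Lambda$ are independent of time when their second argument is below $\frac12\min F$.

\begin{lem}\label{lem:B}
There is $B_0\in C_c^\infty((0,\infty)^2;[0,1])$ whose transport $B(t,Z)$ by \eqref{eq:model} is supported in $\{\rho\le2F(t)\}$ and satisfies $B(t,\sigma,\sigma)=h(t,\sigma)$ for $t\le T$.
\end{lem}
\begin{proof}
Let $\tau_Z$ be the first time at which the trajectory starting from $Z$ lies in $\mathsf V$, with $\tau_Z=T$ if there is none. With $\rho_*=e^{-KT}\sigma_*/2$, put
\[
B_0(Z)=\big(1-\varphi(\rho/\rho_*)\big)\,h(\tau_Z,\sigma).
\]
The first factor equals $1$ on every trajectory that meets the diagonal at a level $\sigma\ge\sigma_*/2$, and $h$ vanishes at the other levels.

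We check smoothness. If $\sigma<\frac12\min F$, then $B_0$ does not involve $\tau_Z$ near $Z$. If $\sigma>2F(\tau_Z)$, then $B_0=0$ near $Z$, because $\tau_Z$ is lower semicontinuous. In the remaining case the diagonal is crossed transversally, by \eqref{eq:Lambda}. So $\tau_Z$ is continuous, and smooth where $0<\tau_Z<T$, while $h$ is independent of time near $0$ and $T$.

Suppose $B_0(Z)\ne0$. For $t\le\tau_Z$ we have $\rho\le\sigma\le F(\tau_Z)\le2F(t)$. If $\sigma\le2\sigma_*$, then $\rho\le2F$ at all times. Otherwise the trajectory stays in $\mathsf V\cap\{\rho\le2F\}$ after $\tau_Z$. Indeed $\Lambda>0$ on the part of the diagonal it could reach, and $\dot\rho\le-2F<2\dot F$ where $\rho=2F$. This proves the claim on the support.

Finally, let a trajectory be at $(\sigma,\sigma)$ at time $t$. The identity $B=h$ is clear if $\sigma\le\frac12\min F$. If $\frac12\min F<\sigma<\min_{[0,t]}\ell$, the diagonal can only be crossed from $\mathsf H$ to $\mathsf V$ up to time $t$, so $\tau_Z=t$. For larger $\sigma$ we have $\sigma>2F(t)$, and both sides vanish.
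\end{proof}

For $0\le k\le N$, let $Z^k(t)$ be the trajectory of \eqref{eq:model} with $Z^k(t_k)=(\sigma_k,\sigma_k)$. Let $z^k$ and $x^k$ be the same point in the other coordinates. Put
\[
m_k=e^{-2S\sigma_k},\qquad Q_k=\frac{m_{k+1}}{m_k}=m_k^{-\e},\qquad A_k(t)=\frac{x^k_2}{x^k_1},\qquad r_k(t)=\max\{x_1^k,x_2^k\}.
\]
Thus $x_1^kx_2^k=m_k$ and $r_k^2=m_k\max\{A_k,A_k^{-1}\}$. The \emph{$k$-th tube} is the rectangle $\max_i|z_i-z_i^k(t)|\le R$. The \emph{tube of $B$} is the union of such rectangles over $\supp B(t)$. Statements about tubes hold for every fixed $R$, with constants depending on $R$.

\begin{lem}\label{lem:geom}
The following hold on $[0,T]$.
\begin{enumerate}[\rm(a)]
\item For $t<t_k$ we have $A_k<1$, and $\Lambda\ge0$ at $Z^k$. Moreover
\[
A_k=Q_{k-1}^{-(1-a)(e^{t_k-t}-1)}\ \text{ on }[t_{k-1}+4,t_k],\qquad A_k=Q_k^{Y(t-t_k)}\ \text{ on }[t_k,t_{k+1}+1].
\]
\item If $j>k$ and $t\le t_k+4$, then $r_j^2\ge m_kQ_k^{10}$.
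\item If $j\ne k$ and $t\le t_{k+1}+1$, the $j$-th and $k$-th tubes are at distance $\gtrsim\max\{r_j,r_k\}$.
\item The $k$-th tube and the tube of $B$ are at distance $\gtrsim m_k^{1/100}$.
\end{enumerate}
\end{lem}
\begin{proof}
The two formulas in (a) follow by solving $\dot\rho=\pm(\ell-\rho)$. Before $t_{k-1}+4$, consider $\Xi=1-\rho(Z^k)/\ell$. At that time $\Xi\ge2C_1\e$, and $\dot\Xi\le-\Xi+C_1\e$ while $0\le\Xi\le1/2$. So, backward in time, $\Xi$ grows exponentially until it reaches $1/2$. Then, by \eqref{eq:Lambda}, the depth decreases exponentially until it reaches $2\sigma_*$. Below this value the equation is autonomous. This proves (a). Since $r_j$ is nonincreasing on $[0,t_j]$, evaluating it at $t_{j-1}+4$ gives (b).

The same argument gives $\rho(Z^k)\le\sigma_k/200$ for $t\le t_k-C\log(1/\e)$. In a time $C\log(1/\e)$ the function $\ell$ changes by a factor close to $1$. Hence
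\begin{equation}\label{eq:early}
\ell(t)\ge2\sigma_k\quad\Longrightarrow\quad t<t_k\ \text{ and }\ \rho(Z^k(t))\le\sigma_k/200 .
\end{equation}

For (c), we claim that if $j<k$, $t\le t_{k+1}+1$ and $Z^j,Z^k$ lie on the same side, then $Z^j$ is strictly deeper. On a given side both depths solve the same scalar equation, so only the times on the diagonal need checking. When $Z^j$ is on the diagonal, its depth is $\sigma_j>\sigma_k\ge\rho(Z^k)$. The point $Z^k$ is on the diagonal only at $t_k$. If $Z^j(t_k)\in\mathsf H$, the order is inherited from earlier times. If $Z^j(t_k)\in\mathsf V$, then by induction on $k$ it is at least as deep as $Z^{k-1}(t_k)$, whose depth is $\sigma_{k-1}(1-\e a)>\sigma_k$. This proves the claim. So the two points have different depths or lie strictly on opposite sides, and (c) follows by compactness of the time interval.

We also have
\begin{equation}\label{eq:late}
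\rho(Z^k(t))\ge0.9\,\ell(t)\qquad\text{for }t\ge t_k .
\end{equation}
In $\mathsf V$ this follows from (a) and the claim. In $\mathsf H$ it is preserved by $\dot\rho=\ell-\rho$.

For (d), let $x(t)$ be the trajectory of a point $Z$ with $B_0(Z)\ne0$ and level $\sigma$. If $\sigma\le\sigma_k/100$, both coordinates of $x$ exceed $m_k^{1/100}$, while one coordinate of $x^k$ is at most $m_k^{1/2}$. Suppose $\sigma>\sigma_k/100$, so that $\ell(\tau_Z)>4\sigma_k$.

When $\ell(t)\ge2\sigma_k$, \eqref{eq:early} gives $x_1^k\ge m_k^{1/400}$. We also have $x_1\le e^{-cS}x^k_1$. For $t\ge\tau_Z$ this holds because $x\in\mathsf V$, so that $x_1\le m_k^{1/200}$. For $t\le\tau_Z$ it follows by solving the depth equation backward from $\tau_Z$.

When $\ell(t)<2\sigma_k$, we have $t>\tau_Z$. So $x\in\mathsf V$ has depth at most $2F\le\sigma_k/100$, and $x_2\ge m_k^{1/200}$. Then $x_2^k\le e^{-cS}x_2$, by (a) for $t\le t_k$ and by \eqref{eq:late} for $t\ge t_k$. In all cases (d) follows.
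\end{proof}

\subsection{The Euler flow follows the model}
Let $b_0(x)=-\frac\pi2KB_0(Z)$ and $\delta_k=Q_k^{-0.35}$. We call a solution of \eqref{eq:E} \emph{admissible} if in $\cC$ it has the form
\[
\omega=\frac\pi2+g+b+\sum_{k=0}^Nw_k,
\]
where each term is transported by the flow, $g(0)=g_0$, $b(0)=b_0$, and $w_k(0)$ is supported in $|z-z^k(0)|\le1$ with $|w_k(0)|\le\delta_k$. Some of the \emph{waves} $w_k$ may be zero. The following estimates are uniform over admissible solutions.

\begin{prop}\label{prop:apriori}
For $t\le T$, the functions $b$ and $w_k$ are supported in their tubes, and $g$ is supported in a fixed compact subset of $\cC$. Moreover $\|Dg\|_{L^\infty}\lesssim1$ and $\|Db\|_{C^3}\lesssim1/S$, and $|Dv|\lesssim1$ near $\supp g$ and on the tube of $B$.

Let $\tilde\chi$, $\tilde u$, $\tilde v$ be generated by $\omega-w_k$. On the $k$-th tube, for $t\le t_{k+1}+1$ and with $\Lambda$ evaluated at $Z^k$,
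\begin{gather}
\tilde v=S\Lambda\,(-1,1)+O(1),\qquad\|D\tilde v\|_{C^3}\lesssim1,\qquad|\nabla\tilde u|\le S|\Lambda|+O(1),\label{eq:tube}\\
\zeta^{-1}D_1\tilde v_2-\zeta D_2\tilde v_1=\pi/2,\label{eq:curl}\\
\|D(\tilde\chi-\chi_0)\|_{C^3}\lesssim Q_k^{-0.4}\qquad\text{if }t\ge t_k.\label{eq:near}
\end{gather}
\end{prop}
\begin{proof}
The proof has three steps.

\step{1}{Trajectories.}
The velocity is log-Lipschitz and tangent to $\partial\cC$. So distances to the origin and to the sides of $\cC$ change at most by fixed powers. In particular $g$ stays in a fixed compact set, while $b$ and the waves stay in a box $\{L^{-1}\le Z_i\le L\}$. The bound on $Dg$ follows from Gr\"onwall's lemma and the standard estimate $\|\nabla u[g]\|_{L^\infty}\lesssim\log(2+\|\nabla g\|_{L^\infty})$.

Let $b^*=-\frac\pi2KB(t,Z)$ and $v^*=S\Lambda(t,\rho)(-1,1)$. In the variable $z$, their Lipschitz constants are $O(1/S)$ and $O(1)$. In \eqref{eq:KS} we can therefore replace $b^*$ by its value on the diagonal at the same radius, with an error $O(1)$. By Lemmas \ref{lem:KS} and \ref{lem:B},
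\[
v[\tfrac\pi2+g+b^*]=v^*+O(1)
\]
on every box of the above form. Also $|v[w_k]|\lesssim S\delta_k\le1$ there.

Let $\mathcal D(t)$ be the largest distance in $z$ between a trajectory of $v$ and the trajectory of $v^*$ with the same initial point, taken over a sufficiently large box. Then $\|b-b^*\|_{L^\infty}\lesssim\mathcal D/S$, and \eqref{eq:KS} gives $|v[b-b^*]|\lesssim\mathcal D$. Hence $\dot{\mathcal D}\lesssim1+\mathcal D$ and $\mathcal D\lesssim1$. This proves the claims on the supports and the first part of \eqref{eq:tube}.

\step{2}{Regularity of $b$.}
By Lemmas \ref{lem:H} and \ref{lem:geom}(d), the fields $v[w_k]$ are bounded in $C^4$ on the tube of $B$. As long as $\|Db\|_{C^3}\le1$, \eqref{eq:KS2} gives there
\[
\|Dv\|_{C^2}\lesssim1,\qquad|D^4v|\lesssim1+S\|D^4b\|_{L^\infty}.
\]
Initially $\|Db\|_{C^3}\lesssim1/S$. Differentiating the transport equation gives first $\|Db\|_{C^2}\lesssim1/S$, and then
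\[
\frac{\de}{\de t}\|D^4b\|_{L^\infty}\lesssim\|D^4b\|_{L^\infty}+S^{-1}\big(1+S\|D^4b\|_{L^\infty}\big).
\]
So $\|Db\|_{C^3}\lesssim1/S$ on all of $[0,T]$. By \eqref{eq:KS2}, $\|Dv[b]\|_{C^3}\lesssim1$ on the boxes.

\step{3}{The $k$-th tube.}
For $j\ne k$, Lemmas \ref{lem:H} and \ref{lem:geom}(c) give on this tube
\begin{equation}\label{eq:mass}
\|\chi[w_j]\|_{C^5}\lesssim\delta_jm_j^2\max\{r_j,r_k\}^{-4}\le1 .
\end{equation}
This proves the second part of \eqref{eq:tube}. The vorticity of $\tilde u$ equals $\pi/2$ on the tube, which is \eqref{eq:curl}. The two terms in \eqref{eq:curl} are $\partial_1\tilde u_2$ and $\partial_2\tilde u_1$. One of them is bounded, hence both are. Since $\partial_i\tilde u_i=\tilde v_i+D_i\tilde v_i$, the last part of \eqref{eq:tube} follows.

Let $t\ge t_k$. A wave with $j<k$ contributes $O(Q_k^{-2})$ to \eqref{eq:near}, by \eqref{eq:mass}. For $j>k$, a derivative $D$ gains a factor $r_k/r_j$ in \eqref{eq:mass}, and $r_k/r_j\le Q_k^{(a-1)/2}$ by Lemma \ref{lem:geom}(a),(b). By \eqref{eq:late} and Lemma \ref{lem:B}, $b$ and $g$ are supported in $|y|\ge Q_kr_k$, so they contribute $O(Q_k^{-1})$. The function $\chi[\pi/2]-\chi_0$ contributes $O(r_k)$.
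\end{proof}

By \eqref{eq:tube}, a trajectory of $\tilde v$ that meets a $k$-th tube stays in a larger $k$-th tube, forward and backward in time. We use this below without further mention.

\subsection{Response of the large scales}
\begin{prop}\label{prop:stab}
Let $\omega$ be admissible, and let $\bar\omega$ be the solution obtained by deleting $w_0,\dots,w_k$ from its initial datum. On the $k$-th tube, for $t\le t_k+4$,
\[
\Big\|\chi\Big[\omega-\bar\omega-\sum_{i\le k}w_i\Big]\Big\|_{C^4}\lesssim Q_k^{-10}.
\]
\end{prop}
\begin{proof}
Let $X,\bar X$ be the two flows. Let $n_*(t)$ be their largest distance in $z$ over initial points in $\supp b_0\cup\supp g_0$. For $j>k$ put
\[
n_j=x_1^j\,m_j^{-1/2}\,\|X-\bar X\|_{L^2(\supp w_j(0))},\qquad\mathcal N=n_*+\sum_{j>k}n_j .
\]
Here $t<t_j$, so $x_1^j=r_j$ and $\Lambda\ge0$ at $Z^j$.

By Proposition \ref{prop:apriori}, $\|b-\bar b\|_{L^\infty}\lesssim n_*/S$ and $\|g-\bar g\|_{L^\infty}\lesssim n_*$. With \eqref{eq:KS}, this gives
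\begin{equation}\label{eq:resp1}
|v[b-\bar b+g-\bar g]|\lesssim n_*
\end{equation}
on all tubes and near $\supp g$. Next, $\int|w_j(0)|\,|X-\bar X|\lesssim m_jn_j/r_j$. Applying the mean value theorem to $y_1y_2H(x,y)$, we find, at points $x$ at distance $d$ from the $j$-th tube,
\begin{equation}\label{eq:resp2}
\|\chi[w_j-\bar w_j]\|_{C^4}\lesssim
\begin{cases}m_jn_j\,d^{-4}&\text{if }d\gtrsim\max\{|x|,r_j\},\\ m_jn_j\,d^{-9}&\text{in general.}\end{cases}
\end{equation}
On the tube of $B$ and near $\supp g$, this is $O(n_j)$ by Lemma \ref{lem:geom}(d). There the deleted waves generate a field $v$ of size $O(m_k^{3/2})$. Hence $\dot n_*\lesssim\mathcal N+m_k^{3/2}$.

To estimate $n_j$, split $u(X)-\bar u(\bar X)$ into three parts.

The first is the increment of $u-u[w_j]$ between $X$ and $\bar X$. By \eqref{eq:tube} it is at most $(S\Lambda+C)|X-\bar X|$. The term $S\Lambda$ is cancelled by $\dot x_1^j=-S\Lambda x_1^j$.

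The second is $u[w_j](X)-u[\bar w_j](\bar X)$. By Lemma \ref{lem:loeper}, $\|u[w_j-\bar w_j]\|_{L^2}\lesssim\|X-\bar X\|_{L^2(\supp w_j(0))}$. The log-Lipschitz bound gives $|u[\bar w_j](X)-u[\bar w_j](\bar X)|\lesssim\delta_j(S|X-\bar X|+e^{-10S})$. So this part contributes $O(n_j+e^{-10S})$ to $\dot n_j$.

The third is the difference of the remaining fields at $\bar X$. It contributes to $\dot n_j$ at most $Cr_j^2$ times the corresponding difference of the fields $v$. By \eqref{eq:resp1}, \eqref{eq:resp2} and \eqref{eq:mass}, this is at most a constant times
\[
r_j^2\Big(n_*+\sum_{j'>k,\ j'\ne j}\frac{m_{j'}n_{j'}}{\max\{r_j,r_{j'}\}^4}+\frac{m_k^2}{r_j^4}\Big)\lesssim\mathcal N+\frac{m_k^2}{r_j^2},
\]
where we used $m_{j'}\le r_{j'}^2$.

By Lemma \ref{lem:geom}(b) we obtain $\dot{\mathcal N}\lesssim\mathcal N+m_kQ_k^{-10}$. Since $\mathcal N(0)=0$, it follows that $\mathcal N\lesssim m_kQ_k^{-10}$. On the $k$-th tube, \eqref{eq:resp2} bounds the contribution of $w_j-\bar w_j$ by $\mathcal N/r_j^2\lesssim Q_k^{-20}$. Lemmas \ref{lem:H} and \ref{lem:geom}(d) bound that of $b-\bar b+g-\bar g$ by $m_k^{-8/100}\mathcal N$. Both are $O(Q_k^{-10})$.
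\end{proof}

\section{The switching mechanism}\label{sec:switch}
We now choose the waves and show that each one controls the next.

Fix a nonzero smooth function $\alpha$, supported in the unit ball, with $0\le\alpha\le1$. Let $\lambda_k=Q_k^{3.04}$. We define the waves in the order $k=N,N-1,\dots,0$. Let $\bar\omega$ be the admissible solution containing only the waves of index larger than $k$, and let $\bar X$ be its flow. Put
\begin{equation}\label{eq:wave}
w_k(0,x)=\delta_k\,\alpha(z-z^k(0))\cos\big(\lambda_k\log\bar X_2(t_k+3,x)\big).
\end{equation}
Let $\omega^{(0)}$ be the admissible solution containing all these waves, and $\omega^{(1)}$ the one in which $w_0$ is omitted. For either solution, define
\[
\mu_k(t)=\int_\cC x_1x_2\,w_k(t,x)\de x,\qquad\mu_k^*=m_k^2Q_k^{-0.8}.
\]

\begin{defn}
The $k$-th wave is \emph{on} if $\mu_k(t)\asymp\mu_k^*$ for $|t-t_{k+1}|\le1/2$, and $\mu_k(t)=\mu_k(t_{k+1})+o(\mu_k^*)$ uniformly for $|t-t_{k+1}|\le S^{-1/2}$. It is \emph{off} if $|\mu_k(t)|\lesssim Q_k^{-0.3}\mu_k^*$ for $|t-t_{k+1}|\le1/2$. An absent wave, including the one of index $-1$, is off.
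\end{defn}

\begin{prop}\label{prop:switch}
Consider $\omega^{(0)}$ or $\omega^{(1)}$, and suppose the $k$-th wave is present. If wave $k-1$ is off, then wave $k$ is on. If wave $k-1$ is on, then wave $k$ is off.
\end{prop}

\begin{proof}
We drop the index $k$ from $w,m,Q,A,r,\delta,\lambda,\mu,\mu^*$, and translate time so that $t_k=0$. All estimates are on the $k$-th tube, where $\zeta\asymp1/A$. For $0\le t\le P+1$ we have $A=Q^{Y(t)}$. Let $J=\{Y\ge2\}$, an interval with right endpoint $t^+<4$. Note that
\[
A/\lambda\le Q^{-0.04},\qquad\mu^*=m^2\delta^2Q^{-0.1}.
\]

Let $\tilde v$ be generated by $\omega-w$, and $\bar v$ by $\bar\omega$. Both satisfy \eqref{eq:tube} and \eqref{eq:curl}. Let $\bar\Theta$ be transported by $\bar v$ with $\bar\Theta(3)=z_2$. Let $\Theta$ be transported by $\tilde v$ and equal to $\bar\Theta$ at the initial time. Transporting the initial wave by $\tilde v$ gives
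\[
\tilde w=\delta\,\tilde\alpha\cos(\lambda\Theta),\qquad\|\tilde\alpha\|_{C^3}+\|D\Theta\|_{C^3}+\|D\bar\Theta\|_{C^3}\lesssim1 .
\]

\step{1}{The reference phase.}
Let $v$ be either of the two fields. By \eqref{eq:curl},
\begin{equation}\label{eq:offdiag}
\|D_1v_2\|_{C^3}\lesssim\min\{1,A^{-1}\},\qquad\|D_2v_1\|_{C^3}\lesssim\min\{1,A\},
\end{equation}
and $D_1v_2\asymp1/A$ is positive when $A$ is large. Differentiating the transport equation gives
\begin{equation}\label{eq:DTheta}
(\partial_t+\bar v\cdot D)D_i\bar\Theta=-D_i\bar v_1\,D_1\bar\Theta-D_i\bar v_2\,D_2\bar\Theta .
\end{equation}
With $i=1$ we obtain $\|D_1\bar\Theta(t)\|_{C^2}\lesssim\big|\int_t^3\min\{1,A^{-1}\}\big|$. Since $A$ is monotone on each side of $t=3$,
\begin{equation}\label{eq:ref}
\|D_1\bar\Theta\|_{C^2}\lesssim1/A\quad\text{on }J,\qquad\|D_1\bar\Theta\|_{C^2}=o(1)\quad\text{for }t\ge-S^{-1/2}.
\end{equation}
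With $i=2$ we obtain $D_2\bar\Theta\asymp1$ at all times. For $t\ge0$ this uses \eqref{eq:ref}, and for $t\le0$ it uses $\int_{t\le0}A\de t=o(1)$. On $[2,3]$ the last term in \eqref{eq:DTheta} with $i=1$ has a fixed sign, so
\begin{equation}\label{eq:tilt0}
D_1\bar\Theta\asymp(3-t)/A\qquad\text{for }2\le t\le3 .
\end{equation}

\step{2}{The signal from the previous wave.}
We claim that for $t\le t^+$
\begin{equation}\label{eq:signal}
\tilde\chi-\bar\chi=\mathbf 1_{\{|t|\le1/2\}}\,\frac4\pi\,\frac{\mu_{k-1}(t)}{|x|^4}+O(Q^{-3.3})\qquad\text{in }C^4 .
\end{equation}
By Proposition \ref{prop:stab}, only the waves $i<k$ need to be considered. Recall that $Q_i\ge Q$ for these. By \eqref{eq:mass}, the waves $i\le k-2$ contribute $O(Q^{-4})$. If $|t|\ge1/2$ and $t\le t^+$, then $r^2\ge mQ^{0.6}$ by Lemma \ref{lem:geom}(a), so wave $k-1$ contributes $O(Q^{-3.55})$. If $|t|\le1/2$, then $r_{k-1}^2=m_{k-1}Q_{k-1}^{a}$. The expansion in Lemma \ref{lem:H} then gives the main term, with an error of size $\delta_{k-1}m_{k-1}^2(1+r_{k-1}^2m^{-3})\lesssim Q^{-3.33}$. This proves \eqref{eq:signal}.

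Let $V=\tilde v-\bar v$, $\vartheta=\Theta-\bar\Theta$ and $\eta=m^{-2}\sup_{|t|\le1/2}|\mu_{k-1}|$. In both cases of the proposition, $\eta\lesssim Q^{-2.8}$. We have
\begin{equation}\label{eq:vartheta}
(\partial_t+\tilde v\cdot D)\vartheta=-V\cdot D\bar\Theta .
\end{equation}
For $|t|\le1/2$, Lemma \ref{lem:geom}(a) gives $m^2/r^4\le e^{-cS|t|}$. Therefore
\begin{equation}\label{eq:varthetabound}
\|\vartheta\|_{C^3}\lesssim\int^{t^+}\|V\|_{C^3}\de t\lesssim\eta/S+Q^{-3.3}\qquad\text{for }t\le t^+ .
\end{equation}
In particular $D_2\Theta\asymp1$ for $t\le t^+$. This persists up to $t=P+1$, by \eqref{eq:offdiag} and the analogue of \eqref{eq:DTheta} for $\Theta$, since $A\ge Q^a$ there.

\step{3}{The self-induced motion of the wave.}
Put $\underline x=\min\{x_1^k,x_2^k\}$ and $\nn f=\|u[f]\|_{L^2}/(m^{1/2}\underline x)$. Lemma \ref{lem:osc} with $j=2$ gives
\begin{equation}\label{eq:passive}
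\nn{\tilde w}\lesssim\delta\max\{1,A\}/\lambda\le\delta Q^{-0.04}.
\end{equation}
Let $d(t)$ be the distance in $L^2$, over the initial support of $w$, between the flows of $u$ and $\tilde u$. By Lemma \ref{lem:loeper}, $\|u[w-\tilde w]\|_{L^2}\lesssim\delta d$. With \eqref{eq:tube}, this gives
\[
\dot d\le(S|\Lambda|+C)\,d+C\delta m^{1/2}x_2^k/\lambda .
\]
For $t\le3$ we have $S|\Lambda|=\dot x_2^k/x_2^k$, so $d\lesssim\delta m^{1/2}x_2^k/\lambda$. For $t\ge3$ we have $S|\Lambda|=\dot x_1^k/x_1^k$, so $d\lesssim\delta m^{1/2}x_1^kQ^3/\lambda$. In both cases
\begin{equation}\label{eq:self}
\nn{w-\tilde w}\lesssim\delta^2Q^{-0.04}.
\end{equation}

\step{4}{A formula for the moment.}
Fix $t$ with $|t-P|\le1/2$. Let $\Phi(\tau)$ be transported by $\tilde v$, with $\Phi(t)$ equal to $x_1x_2$ times a cutoff in $z-z^k(t)$. We take the cutoff so wide that it equals $1$ at time $t$ on every trajectory of $\tilde v$ meeting the support of $w$ or $\tilde w$. Then $\|\Phi\|_{C^2}\lesssim m$. Since $w$ is transported by $\tilde u+u[w]$, an integration by parts gives $\frac{\de}{\de\tau}\int w\Phi=\mathcal B_\tau(w)$, where, with $\psi=\psi[f]$,
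\[
\mathcal B_\tau(f)=\int\partial_1\psi\,\partial_2\psi\,(\partial_1^2\Phi-\partial_2^2\Phi)-\big((\partial_1\psi)^2-(\partial_2\psi)^2\big)\partial_1\partial_2\Phi\de x .
\]
Since $|\nabla^2\Phi|\lesssim m/\underline x^2$, this quadratic form and its associated bilinear form are bounded by $Cm^2$ in the norm $\nn\cdot$. By \eqref{eq:passive} and \eqref{eq:self},
\[
|\mathcal B_\tau(w)-\mathcal B_\tau(\tilde w)|\lesssim m^2\delta^3Q^{-0.08}=Q^{-0.33}\mu^* .
\]
For $\tau\notin J$, \eqref{eq:passive} gives $|\mathcal B_\tau(\tilde w)|\lesssim Q^{-1}\mu^*$. At the initial time, one integration by parts in $x_2$ gives $|\int w\Phi|\lesssim m^2/\lambda\le Q^{-1}\mu^*$. Hence
\begin{equation}\label{eq:moment}
\mu(t)=\int_J\mathcal B_\tau(\tilde w)\de\tau+O(Q^{-0.33}\mu^*).
\end{equation}

\step{5}{The previous wave is off.}
Now $\eta\lesssim Q^{-3.1}$, so $\|\vartheta\|_{C^3}=o(Q^{-3})$ on $J$. Let $\xi=\lambda\nabla\Theta$. For $\tau\in J$, \eqref{eq:ref} gives $\xi_2\asymp\lambda/x_2^k$ and $\|\xi\|_{C^2}\lesssim\lambda/x_2^k$. Put $\psi^\circ=\delta\tilde\alpha|\xi|^{-2}\cos(\lambda\Theta)$. A derivative $\nabla$ falling on $\tilde\alpha$ or $\xi$ costs $1/x_1^k\asymp|\xi|A/\lambda$. Therefore
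\[
-\Delta\psi^\circ-\tilde w=R_1\sin(\lambda\Theta)+R_2\cos(\lambda\Theta),\qquad\|R_1\|_{C^1}\lesssim\frac{\delta A}\lambda,\qquad|R_2|\lesssim\frac{\delta A^2}{\lambda^2}.
\]
By the two parts of Lemma \ref{lem:osc}, $\nabla\psi[\tilde w]$ equals $-\delta\tilde\alpha|\xi|^{-2}\xi\sin(\lambda\Theta)$ up to an error $O(m^{1/2}\underline x\,\delta Q^{-0.08})$ in $L^2$. The bounds for $\partial_1\partial_2\Phi$ and $\partial_2^2\Phi$ are smaller than the one for $\partial_1^2\Phi$ by a factor $1/A\le Q^{-2}$. Thus
\begin{equation}\label{eq:flux}
\mathcal B_\tau(\tilde w)=\delta^2\int\tilde\alpha^2\,\frac{\xi_1\xi_2}{|\xi|^4}\,\sin^2(\lambda\Theta)\,\partial_1^2\Phi\de x+O(Q^{-0.02}\mu^*).
\end{equation}

We compute $\partial_1^2\Phi(\tau)$ on $\supp\tilde\alpha$. Let $z(\tau')$, $\tau\le\tau'\le t$, be the trajectory of $\tilde v$ starting from $z$ at time $\tau$. Along it $\zeta\lesssim Q^{-0.02}$. By \eqref{eq:v0} and \eqref{eq:near},
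\begin{gather*}
\tilde v_1+\tilde v_2=-1+\tfrac\pi2\zeta+O(Q^{-0.04})\quad\text{in }C^2,\\
D_1z(\tau')=(1,0)+O(Q^{-0.02}),\qquad D_1^2z(\tau')=O(Q^{-0.02}).
\end{gather*}
Put $I=\frac\pi2\int_\tau^t\zeta\de\tau'$. Since $A=Q^a$ on $[4,t]$, we have $I\asymp Q^{-0.02}$. From $\log\Phi(\tau)=z_1+z_2+\int_\tau^t(\tilde v_1+\tilde v_2)\de\tau'$ we obtain $D_1\log\Phi=1+I+O(Q^{-0.04})$ and $D_1^2\log\Phi=I+O(Q^{-0.04})$. Consequently
\begin{equation}\label{eq:convex}
x_1^2\,\partial_1^2\Phi=(D_1^2-D_1)\Phi=\Phi\,\big(2I+O(Q^{-0.04})\big)\asymp mQ^{-0.02}.
\end{equation}

The main term in \eqref{eq:flux} is therefore $O(\mu^*A^2Q^{-6})$. Its integral over $J\setminus[2,3]$ is $o(\mu^*)$, because $Y<3$ there. On $[2,3]$, \eqref{eq:tilt0} shows that $\xi_1/\xi_2$ is comparable to $3-\tau$, up to an error $o(1)$. Also $\int\tilde\alpha^2\sin^2(\lambda\Theta)\de x\asymp m$. So the integral over $[2,3]$ is positive and comparable to $\mu^*$, and \eqref{eq:moment} gives $\mu(t)\asymp\mu^*$.

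Finally, the main term in \eqref{eq:flux} depends on $t$ only through \eqref{eq:convex}. When $t$ varies by $S^{-1/2}$, both $\Phi$ and $I$ change by a factor $1+o(1)$. Hence the $k$-th wave is on.

\step{6}{The previous wave is on.}
Now $\eta\asymp Q_{k-1}^{-2.8}$, so $\eta/S\ge Q^{-2.81}$, because $\e$ is small. We show that
\begin{equation}\label{eq:tilt}
|D_1\vartheta|\asymp\eta/S\qquad\text{for }t\in J .
\end{equation}
Along a trajectory of $\tilde v$, \eqref{eq:vartheta} gives
\begin{equation}\label{eq:D1vartheta}
\frac{\de}{\de t}D_1\vartheta=-D_1\tilde v_1\,D_1\vartheta-D_1\tilde v_2\,D_2\vartheta-D_1V\cdot D\bar\Theta-V\cdot DD_1\bar\Theta .
\end{equation}
Let $J_0=[-S^{-1/2},S^{-1/2}]$. By \eqref{eq:signal}, the times outside $J_0$ contribute $o(\eta/S)$ to the integral in \eqref{eq:varthetabound}. In particular $D_1\vartheta=o(\eta/S)$ at the beginning of $J_0$.

On $J_0$, the first two terms in \eqref{eq:D1vartheta} contribute $O(S^{-1/2}\eta/S)$. By \eqref{eq:ref}, $\|D_1\bar\Theta\|_{C^1}=o(1)$ there, and $D_2\bar\Theta=\kappa+o(1)$ along the trajectory, for some $\kappa\asymp1$. So at the end of $J_0$
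\[
D_1\vartheta=-\kappa\int_{J_0}D_1V_2\de t+o(\eta/S).
\]
By \eqref{eq:v} and \eqref{eq:signal},
\[
D_1V_2=-\frac{48}\pi\,\mu_{k-1}(t)\,\frac{x_1^2(x_1^2-x_2^2)}{|x|^8}+O(Q^{-3.3}).
\]
On $J_0$, both $\mu_{k-1}$ and $x_1x_2\asymp m$ are constant up to factors $1+o(1)$. The variable $y=\log(x_2/x_1)$ moves with speed $2S\Lambda(0,\sigma_k)(1+o(1))\asymp S$, and it sweeps an interval that exhausts $\R$ as $S\to\infty$. Since
\[
\frac{x_1^2(x_1^2-x_2^2)}{|x|^8}=\frac{e^{-2y}-1}{(x_1x_2)^2(2\cosh y)^4},\qquad\int_\R\frac{e^{-2y}-1}{(2\cosh y)^4}\de y=\int_\R\frac{\cosh2y-1}{(2\cosh y)^4}\de y>0,
\]
we get $|D_1\vartheta|\asymp\eta/S$ at the end of $J_0$. From then until $t^+$, the last three terms in \eqref{eq:D1vartheta} contribute $o(\eta/S)$, by \eqref{eq:offdiag} and \eqref{eq:signal}. The first changes $D_1\vartheta$ by a factor bounded above and below. This proves \eqref{eq:tilt}.

Let $\tau\in J$. If $A\ge Q^{2.82}$, then \eqref{eq:ref}, \eqref{eq:varthetabound} and \eqref{eq:tilt} give $|D_1\Theta|\asymp\eta/S$ and $|D_1^2\Theta|\lesssim\eta/S$. Lemma \ref{lem:osc} with $j=1$ then yields $\nn{\tilde w}\lesssim\delta Q^{2.81}/\lambda$. If $A\le Q^{2.82}$, then \eqref{eq:passive} gives $\nn{\tilde w}\lesssim\delta Q^{2.82}/\lambda$. In both cases $|\mathcal B_\tau(\tilde w)|\lesssim m^2\delta^2Q^{-0.44}=Q^{-0.34}\mu^*$. By \eqref{eq:moment}, the $k$-th wave is off.
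\end{proof}

\section{Proof of the lower bounds}\label{sec:end}
We first conclude the inviscid argument, and then transfer it to \eqref{eq:NS}. Let $M_0=\pi K/2$, and assume $|\pi/2+g_0|\le M_0$. For large $S$, the functions $g_0$, $b_0$, $w_k(0)$ have disjoint supports, so $|\omega^{(0)}|,|\omega^{(1)}|\le M_0$. It suffices to prove both theorems with the bound $M_0$ in place of $1$. Indeed, we can divide $\omega$ and $\nu$ by $M_0$, rescale time, and then adjust $c$ and $T_0$.

\begin{proof}[Proof of Theorem \ref{teo:holder}]
Let $N\ge1$. By Proposition \ref{prop:switch}, the waves that are on are those of even index in $\omega^{(0)}$ and those of odd index in $\omega^{(1)}$. So the two values of $\mu_N(t_{N+1})$ differ by at least a constant times $\mu_N^*$.

Let $\Phi$ be $x_1x_2$ times a cutoff in $z-z^N(t_{N+1})$ that equals $1$ on the supports of both $N$-th waves. On $\supp\Phi$ each vorticity is $\pi/2$ plus its $N$-th wave, and $|\nabla\Phi|\lesssim1$. Testing $\omega^{(0)}-\omega^{(1)}$ against $\Phi$ bounds $\|u^{(0)}-u^{(1)}\|_{L^1}$ from below by a constant times $\mu_N^*$. This is much larger than $m_N^3=e^{-6\theta^NS}$. On the other hand, the initial data differ by $w_0(0)$, whose $L^2$ norm is $O(\delta_0e^{-S})$. For large $S$ we therefore have
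\begin{equation}\label{eq:gap}
\|(u^{(0)}-u^{(1)})(0)\|_{L^2}\le e^{-S},\qquad\|(u^{(0)}-u^{(1)})(t_{N+1})\|_{L^1}\ge5e^{-6\theta^NS}.
\end{equation}
Since $t_{N+1}=(N+1)P$, and $P,\theta$ do not depend on $N$, the theorem follows.
\end{proof}

The next lemma says that, at fixed viscosity, the solution map is Lipschitz with a constant that is only a power of $\nu$.

\begin{lem}\label{lem:NS}
There is $C_2=C_2(M_0)$ such that, for $\nu\le1/10$, the difference $U$ of the velocities of two solutions of \eqref{eq:NS} with vorticity bounded by $M_0$ satisfies $\|U(t)\|_{L^2}\le\nu^{-C_2t}\|U(0)\|_{L^2}$.
\end{lem}
\begin{proof}
Let $r=\log(1/\nu)$. The energy estimate, the Calder\'on-Zygmund bound and Ladyzhenskaya's inequality give
\[
\frac12\frac{\de}{\de t}\|U\|_{L^2}^2+\nu\|\nabla U\|_{L^2}^2\le CrM_0\|U\|_{L^{2r'}}^2\le CrM_0\|U\|_{L^2}^{2-2/r}\|\nabla U\|_{L^2}^{2/r}.
\]
Since $\nu^{-1/r}=e$, Young's inequality bounds the last term by $\nu\|\nabla U\|_{L^2}^2+C_2r\|U\|_{L^2}^2$.
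\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:lower}]
The proof has two steps.

\step{1}{A datum for each viscosity.}
Let $\gamma_N=6\theta^N(C_2t_{N+1}+1)$, and take $N$ so large that $\gamma_N<1$. Given a small $\nu$, put $S=(C_2t_{N+1}+1)\log(1/\nu)$. By \eqref{eq:gap} and Lemma \ref{lem:NS}, the Navier-Stokes velocities starting from $\omega^{(0)}(0)$ and $\omega^{(1)}(0)$ differ by at most $\nu$ in $L^2$ at time $t_{N+1}$. The two Euler velocities differ by at least $5\nu^{\gamma_N}$ in $L^1$. Hence, for one of the two data,
\begin{equation}\label{eq:onenu}
\|(u^\nu-u)(t_{N+1})\|_{L^1}\ge2\nu^{\gamma_N}.
\end{equation}

This datum is $\pi/2+g_0+f$, where $f\in C_c^\infty(\cC)$ is the sum of $b_0$ and the waves. As $\nu\to0$, the support of $f$ shrinks to the origin. We have $\|b_0\|_{L^1}\to0$ and $\|\nabla b_0\|_{L^1}\lesssim1$. By \eqref{eq:wave}, $\|w_k(0)\|_{L^1}\lesssim m_k$ and $\|\nabla w_k(0)\|_{L^1}\lesssim\lambda_k=m_k^{-3.04\e}$. Interpolation gives $\|f\|_{W^{s,1}}\to0$, provided $3.04\e<1-s$.

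\step{2}{A single datum.}
Let $(N_n)_{n\ge1}$ take every sufficiently large integer value infinitely often. We choose $\nu_n\to0$ and $f_n$ inductively, applying Step 1 with $N=N_n$ and $g_0=\sum_{i<n}f_i$. We take $\nu_n$ so small that the following conditions hold.
\begin{enumerate}[(i)]
\item The support of $f_n$ is disjoint from the previous ones, and $\|f_n\|_{W^{s,1}}\le2^{-n}$.
\item For each $i<n$, adding $f_n$ to the datum changes both $u(t_{N_i+1})$ and $u^{\nu_i}(t_{N_i+1})$ by at most $2^{-n}\nu_i^{\gamma_{N_i}}$ in $L^1$.
\end{enumerate}
Condition (ii) is possible because, for \eqref{eq:E} and for \eqref{eq:NS}, the velocity depends continuously on the datum in $L^2$ within the class of vorticities bounded by $M_0$; see \cite{Y} and Lemma \ref{lem:NS}.

Let $\omega_0$ be the odd periodic extension of $\pi/2+\sum_nf_n$. Then $|\omega_0|\le M_0$ and $\omega_0\in W^{s,1}(\T)$. By \eqref{eq:onenu} and (ii), its solutions satisfy
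\[
\|(u^{\nu_n}-u)(t_{N_n+1})\|_{L^1}\ge\nu_n^{\gamma_{N_n}}\qquad\text{for every }n.
\]
Given a large $T$, choose $N$ with $t_{N+1}\le T<t_{N+2}$. Then $\gamma_N\le e^{-cT}$ for some $c>0$ depending only on $\e$ and $P$. The viscosities $\nu_n$ with $N_n=N$ form the required sequence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} \textsc{H. Abidi, R. Danchin}: \emph{Optimal bounds for the inviscid limit of Navier-Stokes equations.} Asymptot. Anal. \textbf{38} (2004), 35--46.

\bibitem{BC} \textsc{H. Bahouri, J.-Y. Chemin}: \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides.} Arch. Ration. Mech. Anal. \textbf{127} (1994), 159--181.

\bibitem{BEK} \textsc{F. Bernicot, T. M. Elgindi, S. Keraani}: \emph{On the inviscid limit of the 2D Euler equations with vorticity along the $(LMO^\alpha)_\alpha$ scale.} arXiv:1401.1382.

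\bibitem{BN} \textsc{E. Bru\`e, Q.-H. Nguyen}: \emph{Sobolev estimates for solutions of the transport equation and ODE flows associated to non-Lipschitz drifts.} Math. Ann. \textbf{380} (2021), 855--883.

\bibitem{Ch} \textsc{J.-Y. Chemin}: \emph{A remark on the inviscid limit for two-dimensional incompressible fluids.} Comm. Partial Differential Equations \textbf{21} (1996), 1771--1779.

\bibitem{Choi} \textsc{H. Choi}: \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity.} arXiv:2610.37653.

\bibitem{CCS} \textsc{G. Ciampa, G. Crippa, S. Spirito}: \emph{Strong convergence of the vorticity for the 2D Euler equations in the inviscid limit.} Arch. Ration. Mech. Anal. \textbf{240} (2021), 295--326.

\bibitem{CCS2} \textsc{G. Ciampa, G. Crippa, S. Spirito}: \emph{Propagation of logarithmic regularity and inviscid limit for the 2D Euler equations.} arXiv:2402.07622.

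\bibitem{Co} \textsc{M. P. Coiculescu}: \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II.} arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CDE} \textsc{P. Constantin, T. D. Drivas, T. M. Elgindi}: \emph{Inviscid limit of vorticity distributions in the Yudovich class.} Comm. Pure Appl. Math. \textbf{75} (2022), 60--82.

\bibitem{CI} \textsc{P. Constantin, G. Iyer}: \emph{A stochastic Lagrangian representation of the three-dimensional incompressible Navier-Stokes equations.} Comm. Pure Appl. Math. \textbf{61} (2008), 330--345.

\bibitem{CW} \textsc{P. Constantin, J. Wu}: \emph{Inviscid limit for vortex patches.} Nonlinearity \textbf{8} (1995), 735--742.

\bibitem{CDL} \textsc{G. Crippa, C. De Lellis}: \emph{Estimates and regularity results for the DiPerna-Lions flow.} J. Reine Angew. Math. \textbf{616} (2008), 15--46.

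\bibitem{EJ} \textsc{T. M. Elgindi, I.-J. Jeong}: \emph{On singular vortex patches, I: well-posedness issues.} Mem. Amer. Math. Soc. \textbf{283} (2023), no. 1400.

\bibitem{HHY} \textsc{S. He, Y. Huang, J. Yang}: \emph{Fast separation of Euler and Navier--Stokes flows in two dimensions.} arXiv:2610.20540.

\bibitem{HQSZ} \textsc{T. Y. Hou, X. Qin, P. Song, W. Zhang}: \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity.} arXiv:2610.40553.

\bibitem{KS} \textsc{A. Kiselev, V. \v Sver\'ak}: \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation.} Ann. of Math. \textbf{180} (2014), 1205--1220.

\bibitem{Lo} \textsc{G. Loeper}: \emph{Uniqueness of the solution to the Vlasov-Poisson system with bounded density.} J. Math. Pures Appl. \textbf{86} (2006), 68--79.

\bibitem{NSW} \textsc{H. J. Nussenzveig Lopes, C. Seis, E. Wiedemann}: \emph{On the vanishing viscosity limit for 2D incompressible flows with unbounded vorticity.} Nonlinearity \textbf{34} (2021), 3112--3121.

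\bibitem{Se} \textsc{C. Seis}: \emph{A note on the vanishing viscosity limit in the Yudovich class.} Canad. Math. Bull. \textbf{64} (2021), 112--122.

\bibitem{Y} \textsc{V. I. Yudovich}: \emph{Non-stationary flows of an ideal incompressible fluid.} Zh. Vychisl. Mat. i Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}
\end{document}
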